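\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\newtheorem*{mzero}{Theorem M0}
\newtheorem*{mone}{Theorem M1}
\newtheorem*{mtwo}{Theorem M2}
\newtheorem*{mthree}{Theorem M3}
\newtheorem*{mfour}{Theorem M4}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\g}{\mathbf g}
\newcommand{\nn}{\mathbf n}
\newcommand{\scri}{\mathscr I^+}
\newcommand{\ep}{\varepsilon}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\Om}{\Omega}
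\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ethb}{\bar\eth}
\newcommand{\Pc}{\check\Psi_2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stability of Minkowski spacetime outside a timelike cylinder\\ and completeness of null infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exterior stability theorems of Klainerman--Nicol\`o and Shen control a vacuum spacetime outside an outgoing null cone, so they reach only the early part of null infinity. We prove an exterior stability theorem outside a timelike cylinder, which reaches all of it. Suppose that the first outgoing cone is asymptotically flat, that the field on one distant cylindrical shell stays bounded for all time, and that the enclosed Hawking mass stays bounded below. We show that the exterior is then globally smooth, that future null infinity is complete, and that the Bondi four-momentum converges to a timelike limit. We assume no symmetry, no decay in time, and no field equation inside the cylinder. The outgoing radiation may have high frequency and may carry away a fixed fraction of the mass.
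\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Einstein vacuum equations and null infinity}

An isolated gravitating system is modelled by a spacetime $(\MM,\g)$ which, away from a bounded source, is nearly flat and solves
\begin{equation}
\mathbf{Ric}(\g)=0 .
\end{equation}
Its radiation is recorded at future null infinity $\scri$. In the formulation of Christodoulou \cite{Chr}, the weak cosmic censorship conjecture asserts that $\scri$ is complete for generic asymptotically flat data of any size.

The conjecture has a near-zone part and a far-zone part. In the near zone one has to show that nothing singular leaves the source. In the far zone one has to show that a region which is fed with bounded signals for an infinite time does not itself break down, and that the recoil does not push the source out to $\scri$. This paper is about the far-zone part.

\subsection{Previous works}

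The stability of Minkowski spacetime is due to Christodoulou and Klainerman \cite{CK}. The decay required of the data was lowered by Bieri \cite{Bieri} and by Shen \cite{Shen23}, who recently reached the borderline rate \cite{Shen26}. Luk, Oh and Warnick \cite{LOW} gave a proof in a Newman--Unti gauge normalized on a central geodesic. These are small data results.

For large data, Klainerman and Nicol\`o \cite{KN} proved stability outside a sufficiently early outgoing cone. Shen \cite{Shen22} reproved this for all decay rates $s>3$ by the $r^p$ method of Dafermos and Rodnianski \cite{DR}; see also \cite{Hintz23,Shen24}. These theorems give $\scri$ up to some retarded time. Li and Zhu \cite{LZ} showed that $\scri$ extends for a short retarded time beyond a complete cone with suitable decay.

Completeness of $\scri$ is known near Schwarzschild and subextremal Kerr \cite{DHRT,KS,Hintz26}. There it is obtained together with decay in time, which is proved in the near and far zones at once. For quasilinear wave equations, the two zones are treated in a modular way in \cite{DHRT22}, again with decay. In spherical symmetry, Dafermos \cite{Daf} deduced completeness from the presence of a single trapped surface, for a large class of matter models. We know of no earlier criterion for completeness which assumes neither symmetry nor closeness to a given solution.

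\subsection{Rough version of the main theorem}

The precise statement is Theorem \ref{main}.

\begin{thm}[Main Theorem (first version)]
Let $(\MM,\g)$ be a maximal globally hyperbolic spacetime which is vacuum outside a timelike cylinder of radius $R$. Let $\La\ge1$, and let $M/R$ be small in terms of $\La$. Assume that:
\begin{itemize}
\item the first outgoing cone has the curvature decay of \cite{Shen22} for some $s>3$;
\item on the shell $R\le r\le eR$ the field is bounded, for all time, by $\La$ times the size of the far field of a radiating source of mass $M$;
\item the sections of the cylinder have Hawking mass at least $M$.
\end{itemize}
Then the exterior is foliated by complete outgoing cones, with estimates that are uniform in time. Future null infinity is complete, the total radiated energy is finite, and the Bondi four-momentum has a timelike limit.
\end{thm}

The source may consist of black holes, matter or both, and it need not settle down. The theorem is a criterion: it does not prove the bounds on the shell, and so it does not prove weak cosmic censorship. It shows that, for a source which stays inside a fixed cylinder and keeps a positive mass, nothing else is needed. Systems that break up into receding bodies are not covered.

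The proof has three main ingredients.
\begin{enumerate}
\item We use the Newman--Unti gauge \cite{NU} attached to the cylinder, with a parallel frame, in which no derivative is lost. As in \cite{LOW}, some metric coefficients then diverge as $r\to\infty$. In \cite{LOW} they are harmless because they decay in retarded time $u$. Here they do not decay, and a direct estimate grows exponentially in $u$.
\item The divergent terms describe the acceleration of the cylinder relative to $\scri$. We remove them by passing to a Bondi frame, which is possible as long as the cylinder is almost at rest in that frame. An $r^p$ estimate whose weight decays towards the past then gives a bound that is uniform in $u$.
\item We show that boundedly many Bondi frames suffice for all time. By the mass loss formula, a change of velocity has to be paid for with rest mass, and the rest mass cannot run out.
\end{enumerate}
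The use of $r^p$ weights for Bianchi pairs goes back to \cite{Hol} and is the method of \cite{Shen22}. Weights that depend on $u$ and grow towards the future appear in \cite{LOW}. Parallel frames are used to avoid a loss of derivatives in \cite{KS}. The mass loss formula is classical \cite{BBM,Sachs,Geroch,PR}; we derive it again because our spacetimes need not have a smooth conformal boundary.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{sec2} fixes the gauge and lists the equations.
\item Section \ref{sec3} states the main theorem and reduces it to Theorems M0--M4.
\item Sections \ref{sec4} and \ref{sec5} bound the whole geometry in terms of one curvature component.
\item Section \ref{sec6} controls the recoil.
\item Section \ref{sec7} bounds the remaining curvature component uniformly in time.
\item Section \ref{sec8} contains the extension argument and the proof of completeness.
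\end{itemize}

\section{Preliminaries}\label{sec2}

\subsection{Geometric set-up}

We use the signature $(+,-,-,-)$ and the Newman--Penrose conventions \cite{NP}. By scaling, the cylinder has radius $1$.

\begin{df}\label{defext}
Let $(\MM,\g)$ be a smooth globally hyperbolic spacetime. A \emph{timelike exterior region} is a closed connected set $\EE\subset\MM$, lying in the future of a Cauchy hypersurface, on which $\mathbf{Ric}=0$. We require $\EE$ to be a $4$--manifold with boundary $\TT\cup C_0$ and corner $S_0=\TT\cap C_0$, with the following properties.
\begin{enumerate}
\item[(E1)] $\TT$ is timelike and is foliated by spacelike spheres $S_u$, $u\in[0,\infty)$.
\item[(E2)] $C_0$ is generated by the outgoing null normals of $S_0$. These are future complete, and $\EE$ lies on the future side of $C_0$. We set $u=0$ on $C_0$.
\item[(E3)] No future-directed causal curve of $\MM$ runs from a point of $\TT\cup C_0$ to a point of $\TT\cup C_0$ with smaller $u$.
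\item[(E4)] If $H\subset\operatorname{int}\EE$ is a compact spacelike hypersurface with boundary which is acausal in $\MM$, then every vacuum development of the interior of $H$ embeds isometrically in $\MM$, extending the inclusion.
\end{enumerate}
\end{df}

Condition (E4) says that the exterior has not been cut short artificially. It holds in the maximal development of vacuum Cauchy data, by \cite{CBG} and the fact that $H$ is part of a spacelike Cauchy hypersurface \cite{BS}.

On $\TT$, let $l$ be the outgoing null normal of $S_u$ such that $\g(l,Y)=Y(u)$ for all $Y$ tangent to $\TT$. Complete it to a null tetrad $(l,n,m,\bar m)$ with $m$ tangent to $S_u$. The possible phases of $m$ form a circle bundle over $\TT$. We fix an identification of this bundle with $[0,\infty)\times G$, where $G=SO(3)$ is the oriented frame bundle of the unit sphere $(\mathbb S^2,h_0)$.

Let $\Phi(u,r,x)$ be the point with affine parameter $r-1$ on the geodesic which leaves $(u,x)\in\TT$ with velocity $l$. We transport the tetrad parallel along these geodesics. Where $\Phi$ is a local diffeomorphism, we pull everything back by $\Phi$. Then $u$ is an optical function with level sets $C_u$, we have $l=\operatorname{grad}u=\pr_r$, and the spin coefficients satisfy
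\[
\kappa=\epsilon=\pi=0,\qquad \rho=\bar\rho,\qquad \tau=\bar\alpha+\beta .
\]

Let $V$ generate the circle action on $G$. A quantity of spin weight $\mathsf s$ is a function of $(u,r)$ and of a point of $G$ such that $Vf=i\mathsf sf$. Put
\[
\om:=\gamma+\bar\gamma,\qquad \eth:=m+\mathsf s(\bar\alpha-\beta),\qquad \Delta:=n-\mathsf s(\gamma-\bar\gamma).
\]
The operators $\eth$ and $\Delta$ are the horizontal lifts of $m$ and $n$. They are therefore vector fields, of the form
\begin{equation}
\eth=\xi+y\,\pr_r,\qquad \Delta=\pr_u+X+U\pr_r ,
\end{equation}
where $\xi$ (complex) and $X$ (real) are tangent to $G$. We have $[V,\xi]=i\xi$ and $[V,X]=0$.

We write $\eth_0$ for the Levi-Civita lift of the null vector $m$ of the unit sphere. It is left invariant on $G$, and $[\eth_0,\ethb_0]=iV$. In Minkowski spacetime $\xi=\eth_0/r$, $U=-\frac12$, $\rho=-\frac1r$, $\mu=-\frac1{2r}$, and all the other quantities below vanish.

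The curvature components $\Psi_0,\dots,\Psi_4$ correspond to $\alpha,\beta,(\rho,\si),\underline\beta,\underline\alpha$ in \cite{CK,Shen22}. The shears $\si$ and $\la$ correspond to $\widehat\chi$ and $\widehat{\underline\chi}$. We set
\[
\Pc:=\Psi_2+\si\la .
\]

\subsection{Null structure equations}

The formulas in this subsection and the next are the vacuum equations of \cite{NP}, written in our gauge. The radial equations are
\begin{equation}\label{radial}
\begin{aligned}
\pr_r\rho&=\rho^2+|\si|^2, & \pr_r\si&=2\rho\si+\Psi_0,\\
\pr_r\tau&=\rho\tau+\si\bar\tau+\Psi_1, & \pr_r\om&=2|\tau|^2+2\Re\Psi_2,\\
\pr_r\mu&=\rho\mu+\si\la+\Psi_2, & \pr_r\la&=\rho\la+\bar\si\mu,\\
\pr_r\xi&=\rho\xi+\si\bar\xi+i\Psi_1V, & \pr_ry&=\rho y+\si\bar y-\tau,\\
\pr_rX&=\bar\tau\xi+\tau\bar\xi-2(\Im\Psi_2)V,\qquad & \pr_rU&=\bar\tau y+\tau\bar y-\om,\\
\pr_r\nu&=\bar\tau\mu+\tau\la+\Psi_3 .
\end{aligned}
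\end{equation}
We also need
\begin{align}
(\Delta-\om)\si&=\eth\tau-\tau^2-\mu\si-\rho\bar\la,\label{Dsigma}\\
(\Delta+\om)\la&=(\ethb+\bar\tau)\nu-(\mu+\bar\mu)\la-\Psi_4,\label{Dlambda}\\
\Psi_3&=(\ethb+\bar\tau)\mu-(\eth+\tau)\la,\label{codazzi}
\end{align}
and the commutation identities
\begin{align}
[\eth,\ethb]&=(\mu-\bar\mu)\pr_r+2i\Re(\rho\mu-\Pc)V,\label{comm1}\\
[\eth,\Delta]f&=-\bar\nu\pr_rf+\mu\eth f+\bar\la\ethb f\qquad\text{if }Vf=0.\label{comm2}
\end{align}

\subsection{Bianchi equations}

For $j=0,1,2,3$, the Bianchi pair $(\Psi_j,\Psi_{j+1})$ satisfies
\begin{equation}\label{bianchi}
\begin{aligned}
\big(\Delta-(2-j)\om+(j+1)\mu\big)\Psi_j-\big(\eth-(5-2j)\tau\big)\Psi_{j+1}&=j\nu\Psi_{j-1}+(3-j)\si\Psi_{j+2},\\
\big(\pr_r-(4-j)\rho\big)\Psi_{j+1}-\big(\ethb-(2-j)\bar\tau\big)\Psi_j&=-j\la\Psi_{j-1}.
\end{aligned}
\end{equation}
Combining these with \eqref{radial}--\eqref{Dlambda} gives
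\begin{align}
\pr_r\Pc&=3\rho\Pc+(\ethb-\bar\tau)\Psi_1+|\si|^2\mu,\label{rPc}\\
\Delta\Pc&=(\eth-\tau)\Psi_3+2\nu\Psi_1-3\mu\Psi_2+\la\big(\eth\tau-\tau^2-\mu\si-\rho\bar\la\big)\notag\\
&\quad+\si\big((\ethb+\bar\tau)\nu-(\mu+\bar\mu)\la\big).\label{uPc}
\end{align}

\subsection{Sobolev inequalities and radial evolution}\label{ssob}

Fix an integer $N\ge20$ and a number $0<\delta\le\frac14$. Put $z:=\log r$. Let $O_1,O_2,O_3$ be the right invariant vector fields of $G$, which commute with $\eth_0$ and $V$. Let $\mathfrak d$ stand for any of $\pr_z,O_1,O_2,O_3$, and normalize the Haar measure of $G$ to have mass $4\pi$. We set
\[
[f]^2(u,r):=\sum_{|I|\le N}\int_G|\mathfrak d^If|^2,\qquad
|f|_k(u,r):=\|f(u,\cdot)\|_{H^k([z,z+1]\times G)} .
\]
Vector fields on $G$ are measured through their components.

The boxes $[z,z+1]\times G$ have dimension $4$. Hence, for $k\ge3$, $|\cdot|_k$ is an algebra norm which controls $C^{k-3}$. On a box we also have $\|[\mathfrak d^I,a]\mathfrak df\|_{L^2}\les|a|_N|f|_N$ for $|I|\le N$. A cone of $z$--length at least $1$ can be covered by boxes with bounded overlap. So the product and commutator estimates carry over to integrals $\int w[\,\cdot\,]^2dr$ for any weight with $|\pr_zw|\les w$.

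A radial equation is an ordinary differential equation for the restriction of the unknown to the moving box, with values in the Banach algebra $H^k([0,1]\times G)$. In particular,
\begin{equation}\label{evol}
\pr_rf=F\quad\Longrightarrow\quad |f|_k(u,r)\les|f|_k(u,1)+\int_1^r|F|_k(u,r')\,dr' .
\end{equation}
If the integral converges as $r\to\infty$, then $f$ tends in $|\cdot|_k$ to a limit independent of $r$.

\section{Main theorem}\label{sec3}

\subsection{Fundamental norms}

We use the exponents
\[
a_0=3+\delta,\qquad a_1=\tfrac52+\delta,\qquad a_2=2+\delta,\qquad a_3=\tfrac54,\qquad a_4=\tfrac34 .
\]
The fluxes and the localized bulk norms of the curvature are
\[
\|\Psi_j\|_u^2:=\int_{C_u}r^{2a_j-1}[\Psi_j]^2dr,\qquad
\RR_j:=\sup_u\|\Psi_j\|_u,\qquad
\BB_j^2:=\sup_{u_*}\int_0^{u_*}e^{u-u_*}\|\Psi_j\|_u^2\,du .
\]
They are computed in the region under consideration. Note that $\BB_j\le\RR_j$ and $|\Psi_j|_N\les r^{-a_j}\RR_j$. The norm $\|\Psi_0\|_u$ is the flux $\|r^{s/2}\alpha\|_{L^2(C_u)}$ of \cite{Shen22} with $s=3+2\delta$, taken with $N$ derivatives.

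The \emph{shell} is the region $1\le r\le e$, so $|f|_N(u,1)$ is the norm of $f$ on the shell at time $u$. We denote
\[
\Gamma:=\Big(\rho+\frac1r,\ \mu+\frac1{2r},\ \tau,\ \om,\ y,\ U+\frac12,\ X,\ r\xi-\eth_0\Big).
\]
The Hawking mass of $S_u$ is $m_H(S_u)=\sqrt{|S_u|/16\pi}\,\big(1-\frac1{2\pi}\int_{S_u}\rho\mu\big)$.

\subsection{Main theorem}

\begin{thm}[Main Theorem]\label{main}
For every $\La\ge1$ there are $\ep_0>0$ and $C$, depending only on $N,\delta,\La$, such that the following holds whenever $0<M\le\ep\le\ep_0$. Let $\EE$ be a timelike exterior region, and suppose that $\Phi$ is defined and is a local diffeomorphism on the shell. Assume that for all $u\ge0$
\begin{gather}
|(\Psi_0,\Psi_1,\Pc,\si)|_N(u,1)\le\La M,\tag{H1}\\
|(\Gamma,M\la,M\nu,M\Psi_3)|_N(u,1)\le\La\ep,\tag{H2}\\
\int_u^{u+1}|(\la,\nu,\Psi_3,M\Psi_4)|_N^2(u',1)\,du'\le\La^2\ep^2,\tag{H3}\\
m_H(S_u)\ge M,\tag{H4}
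\end{gather}
and that on the initial cone
\begin{equation}
\|\Psi_0\|_0\le\La M,\qquad \|\Psi_1\|_0+\|\Psi_2\|_0+M\|\Psi_3\|_0\le\La\ep.\tag{H5}
\end{equation}
Then:
\begin{enumerate}
\item $\Phi$ is a diffeomorphism from $[0,\infty)\times[1,\infty)\times\mathbb S^2$ onto $\EE$. In particular all the cones $C_u$ are complete.
\item We have $\RR_0\le CM$ and $\RR_1+\RR_2+M(\RR_3+\BB_4)\le C\ep$, and the estimates of Theorem M0 below hold throughout $\EE$.
\item Future null infinity is complete in the sense of \cite{Chr}. That is, the ingoing null geodesics normal to $\{u=0,\,r=r_0\}$, with velocity $k$ normalized by $\g(k,l)=1$, have affine length in $\EE$ tending uniformly to infinity as $r_0\to\infty$.
\item The Bondi four-momentum exists and obeys the mass loss formula \eqref{massloss}. The total radiated energy is at most $CM$. As $u\to\infty$, the four-momentum converges to a future timelike vector of rest mass at least $M/2$.
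\end{enumerate}
\end{thm}

\begin{rk}
Suppose that a uniform neighbourhood of the shell carries coordinates in which $S_u=\{x^0=u,\ |x|=1\}$ and $\g$ is within $\La M$ of the Minkowski metric in $C^{N+3}$. Geodesics and parallel frames depend smoothly on the metric, so (H1)--(H3) hold with $\ep=M$ and a larger $\La$. Thus, given (H5), a spacetime which merely stays close to a Kerr solution on one distant shell has a complete null infinity. The extremal case is included.
\end{rk}

\begin{rk}
The choice $\ep=M^{1/2}$ allows strong radiation. Consider a burst with news of size $1$ and duration $M$, which carries energy comparable to $M$. On the shell, the Bondi--Sachs expansion gives it the sizes $\si,\Psi_0,\Psi_1,\Psi_2=O(M)$, $\la,\nu,\Psi_3=O(1)$ and $\Psi_4=O(M^{-1})$. These are compatible with (H1)--(H3), which involve no derivative in $u$. In particular the curvature need not be small.
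\end{rk}

\begin{rk}
Assumption (H4) cannot be dropped. In Minkowski spacetime, take the light cones of a world line with constant acceleration $\ep$. The other assumptions hold, but the cylinder reaches $\scri$ at a finite Bondi time, and property 3 fails.
\end{rk}

\subsection{Main intermediate results}

For $u_1\ge0$, $L\ge1$ and $0<\varkappa\le1$, the \emph{bootstrap regions} are the following subsets of $\{r\ge1\}$:
\begin{align*}
\KK(u_1)&:=\{0\le u\le u_1\},\\
\KK(u_1,L,\varkappa)&:=\KK(u_1)\cup\Big\{u_1\le u\le u_1+\varkappa,\ \ u+\frac{\varkappa}{L}(z-1)\le u_1+\varkappa\Big\}.
\end{align*}
Every cone in such a region has $z$--length at least $1$. Given a constant $A\ge\La$, the bootstrap assumption on a region is that $\Phi$ is defined and is a local diffeomorphism there, and that
\begin{equation}
\RR_0\le AM,\qquad \RR_1+\RR_2\le\ep^{\frac12},\qquad \RR_3+\BB_4\le\ep^{\frac34}/M.\tag{B}
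\end{equation}

From now on (H1)--(H5) are in force, and $\ep_0$ is small in terms of $N,\delta,\La,A$. Constants in $\les$ depend only on $N$ and $\delta$. Constants in $\les_A$ and $O(\cdot)$ may also depend on $\La$ and $A$. Unless another norm is named, $f=O(b)$ means $|f|_N\les_Ab$.

\begin{mzero}
Assume (B), and put $\mathfrak e:=\ep+\RR_1+\RR_2$. Then
\begin{gather*}
r^2\si=O(M),\qquad r\la=O(\ep/M),\qquad \nu=O(\ep/M+\RR_3),\\
r^2\rho+r,\quad r\mu+\tfrac12,\quad r\tau,\quad r\xi-\eth_0,\quad y,\quad X,\quad \om,\quad r^{-1}(U+\tfrac12)\ =\ O(\mathfrak e).
\end{gather*}
On the complete cones, $r^2\si,r\la,r\mu,r\tau,r\xi,y,X,\om,\nu$ converge in $|\cdot|_N$, uniformly in $u$, to limits $\si^\infty,\la^\infty,\dots,\nu^\infty$ which are independent of $r$. Moreover $y^\infty=-\tau^\infty$, and
\begin{equation}\label{asym}
X-X^\infty=O(\mathfrak e/r),\qquad \om-\om^\infty=O(\mathfrak e/r),\qquad U+\om^\infty r+\tfrac12=O(\mathfrak e).
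\end{equation}
\end{mzero}

\begin{mone}
Assume (B). Then $\RR_1+\RR_2+M(\RR_3+\BB_4)\les_A\ep$. If the region is $\KK(u_1,L,\varkappa)$, then also
\[
\|\Psi_0\|_u\le C_0\big(\|\Psi_0\|_{u_1}+\La M\big)\qquad\text{for }u\ge u_1,
\]
where $C_0\ge1$ depends only on $N,\delta$.
\end{mone}

On $\KK(u_1)$, the vector field $\xi^\infty$ defines a metric $h=h(u)$ on $\mathbb S^2$: the projections of $\sqrt2\Re\xi^\infty$ and $\sqrt2\Im\xi^\infty$ are orthonormal. It is the limit of $r^{-2}$ times the metric of the spheres of constant $u$ and $r$. The generator of $\scri$ is
\[
\nn:=\pr_u+X^\infty .
\]

\begin{df}
A \emph{Bondi factor} is a positive function $\Om$ on $[0,u_1]\times\mathbb S^2$ such that $\nn\Om=\om^\infty\Om$ and $\Om^{-2}h$ has Gauss curvature $1$. An interval $I\subset[0,u_1]$ is \emph{$\eta$--inertial} if some Bondi factor satisfies $|\Om-1|\le\eta$ on $I\times\mathbb S^2$.
\end{df}

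The Bondi time along a generator is $\int du/\Om$. In the next two theorems $\ep_0$ is also small in terms of $\eta$.

\begin{mtwo}
Let $0<\eta<1$ and assume (B) on $\KK(u_1)$. Then $[0,u_1]$ is the union of at most $J$ consecutive closed $\eta$--inertial intervals. The number $J$ depends on $N,\delta,\La,\eta$, but not on $A$ or $u_1$.
\end{mtwo}

\begin{mthree}
There are $\eta_0\in(0,\frac1{10})$ and $C_1\ge1$, depending only on $N,\delta$, with the following property. If (B) holds on $\KK(u_1)$ and $[u_a,u_b]$ is $\eta_0$--inertial, then
\[
\|\Psi_0\|_u\le C_1\big(\|\Psi_0\|_{u_a}+\La M\big)\qquad\text{for }u\in[u_a,u_b].
\]
\end{mthree}

\begin{mfour}
Assume that (B) holds on $\KK(u_1)$ and that $\RR_0\le A'M$ there, where $A\ge2C_0(A'+\La)$. Then (B) holds on $\KK(u_1+\frac12)$.
\end{mfour}

\subsection{Proof of the main theorem}

Let $J$ be given by Theorem M2 for $\eta=\eta_0$. Set $A':=(2C_1)^J\La$ and $A:=2C_0(A'+\La)$, and then fix $\ep_0$.

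By (H5), assumption (B) holds on $\KK(0)$. Suppose it holds on $\KK(u_1)$. Applying Theorem M3 on each of the intervals of Theorem M2, we get $\RR_0\le A'M$ on $\KK(u_1)$. By Theorem M4, (B) holds on $\KK(u_1+\frac12)$. By induction it holds for every $u_1$, and property 2 follows from Theorems M0 and M1. Properties 1, 3 and 4 are deduced in Section \ref{sconc}.

\section{Ricci coefficients estimates (Theorem M0)}\label{sec4}

We integrate \eqref{radial} outwards from the shell, as explained in Section \ref{ssob}.

\smallskip\noindent\textbf{Step 1. Expansion and shear.}
Put $\hat\rho:=\rho+1/r$. Then
\[
\pr_r(r^2\hat\rho)=r^2(\hat\rho^2+|\si|^2),\qquad \pr_r(r^2\si)=2\hat\rho\,r^2\si+r^2\Psi_0,
\]
and $r^2\Psi_0=O(Mr^{-1-\delta})$. By (H1), (H2) and a continuity argument, $r^2\hat\rho=O(\ep)$ and $r^2\si=O(M)$. In particular, the operator $\mathcal Sf:=\hat\rho f+\si\bar f$ has coefficients $O(\ep r^{-2})$.

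\smallskip\noindent\textbf{Step 2. The quantities $\tau,\xi,y$.}
We have
\[
\pr_r(r\tau)=\mathcal S(r\tau)+r\Psi_1,\qquad \pr_r(r\xi)=\mathcal S(r\xi)+ir\Psi_1V,\qquad \pr_r(ry)=\mathcal S(ry)-r\tau,
\]
with $r\Psi_1=O(\mathfrak e\,r^{-\frac32-\delta})$. Gronwall's inequality shows that $r\tau$, $r\xi-\eth_0$ and $y$ are $O(\mathfrak e)$. On a complete cone it also gives
\begin{equation}\label{tauy}
r\tau-\tau^\infty,\quad r\xi-\xi^\infty,\quad y+\tau^\infty\ =\ O(\mathfrak e\,r^{-\frac12-\delta}).
\end{equation}

\smallskip\noindent\textbf{Step 3. The quantities $X,\om,U$.}
Since $\Psi_2=O(\mathfrak e\,r^{-2-\delta})$, both $\pr_rX$ and $\pr_r\om$ are $O(\mathfrak e\,r^{-2})$. This gives the claims for $X$ and $\om$. It follows that $\pr_rU=O(\mathfrak e)$, so $U+\frac12=O(\mathfrak e\,r)$. On a complete cone, \eqref{tauy} gives
\[
\om=\om^\infty-\frac{2|\tau^\infty|^2}r+O(\mathfrak e\,r^{-1-\delta}),\qquad
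\bar\tau y+\tau\bar y=-\frac{2|\tau^\infty|^2}r+O(\mathfrak e\,r^{-1-\delta}).
\]
The terms of order $1/r$ cancel in $\pr_rU$. Thus $\pr_rU=-\om^\infty+O(\mathfrak e\,r^{-1-\delta})$, which completes the proof of \eqref{asym}.

\smallskip\noindent\textbf{Step 4. The quantities $\mu,\la,\nu$.}
The functions $\hat\mu:=r\mu+\frac12$ and $\hat\la:=Mr\la$ satisfy
\[
\pr_r\hat\mu=\hat\rho(\hat\mu-\tfrac12)+\frac\si M\hat\la+r\Psi_2,\qquad
\pr_r\hat\la=\hat\rho\hat\la+M\bar\si(\hat\mu-\tfrac12).
\]
The coefficient $\si/M$ is $O(r^{-2})$, so Gronwall's inequality gives $\hat\mu,\hat\la=O(\mathfrak e)$. The second equation then improves this to $\hat\la=O(\ep+M^2)=O(\ep)$. Finally, $\pr_r\nu=O\big((\ep/M+\RR_3)r^{-5/4}\big)$. All these right-hand sides are integrable uniformly in $u$, so the limits exist. This proves Theorem M0. \qed

\section{Curvature estimates (Theorem M1)}\label{sec5}

\subsection{Estimates for general Bianchi pairs}

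An operator $\mathsf a=a^0\pr_z+\sum a^iO_i+a$ is called \emph{$\eta$--small} if all its coefficients satisfy $|\cdot|_N\le\eta$ everywhere. It is called \emph{real} if $a^0$ and the $a^i$ are real. We write $\iint$ for integration with respect to $du\,dr$.

\begin{lem}\label{energy}
There is $\eta_1>0$, depending only on $N$, with the following property. Let $c\in\{1,2,3,4\}$. Let $\mathsf a,\mathsf a',\mathsf b,\mathsf b',\mathsf d$ be $\eta_1$--small, with $\mathsf a,\mathsf a',\mathsf d$ real, and with the principal parts of $\mathsf b$ and $\mathsf b'$ conjugate to each other. On the part $u_a\le u\le u_*$ of a bootstrap region, let $(\phi,\psi)$ vanish near the inner boundary and solve
\begin{equation}\label{model}
\begin{aligned}
(\pr_u+\mathsf a')\phi-\frac1r\Big(\frac12\pr_z+\frac12+\mathsf a\Big)\phi-\frac1r(\eth_0+\mathsf b)\psi&=F,\\
\frac1r(\pr_z+c+\mathsf d)\psi-\frac1r(\ethb_0+\mathsf b')\phi&=F'.
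\end{aligned}
\end{equation}
Let $w(u,r)>0$ satisfy $|\pr_uw|+|\pr_zw|\le10w$ and $\pr_zw\le(2c-\frac12)w$. Put $\mathcal F(u):=\int_{C_u}w[\phi]^2dr$. Then
\begin{equation}\label{rough}
\mathcal F(u_*)+\iint\frac wr[\psi]^2\les\mathcal F(u_a)+\iint w\big([\phi]^2+[F]^2+r[F']^2\big).
\end{equation}
If in addition $\mathsf a'=0$ and $\pr_zw-2r\pr_uw\ge3w$, then
\begin{equation}\label{sharp}
\mathcal F(u_*)+\iint\frac wr\big([\phi]^2+[\psi]^2\big)\les\mathcal F(u_a)+\iint rw\big([F]^2+[F']^2\big).
\end{equation}
\end{lem}

\begin{proof}
We cut off the complete cones by $u+z\le v_*$, and let $v_*\to\infty$ at the end.

Multiply the equations by $2w\bar\phi$ and $2w\bar\psi$, add them, take the real part and integrate. The angular terms combine to $-\frac{2w}r\Re(\eth_0+\mathsf b)(\bar\phi\psi)$, up to terms of order zero, and $\eth_0$ is divergence free. After integrating by parts, the bulk is
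\begin{equation}\label{bulk}
\frac1{2r}\big(\pr_zw-2r\pr_uw-2w\big)|\phi|^2+\frac1r\big(2cw-\pr_zw\big)|\psi|^2 .
\end{equation}
The errors are bounded by $C\eta_1\frac wr(|\phi|^2+|\psi|^2)$, together with $C\eta_1w|\phi|^2$ if $\mathsf a'\ne0$.

The outer boundary consists of pieces of cones and of hypersurfaces $u+\theta z=\text{const}$ with $0<\theta\le1$. On the latter the boundary term is $w$ times
\[
p_1|\phi|^2+p_2|\psi|^2-2\Re(p_3\bar\phi\psi),\qquad p_1\ge\frac13,\quad p_2\ge\frac\theta{2r},\quad |p_3|\les\frac{\eta_1\theta}r .
\]
This is nonnegative. The coefficient of $|\psi|^2$ in \eqref{bulk} is at least $\frac w{2r}$. Under the additional assumption, so is that of $|\phi|^2$. Young's inequality now gives both estimates without derivatives.

Next we apply $\pr_z^kO^I$, with $k+|I|\le N$, to the first equation and to $r$ times the second. We use the identity $\pr_z^k(r^{-1}f)=r^{-1}(\pr_z-1)^kf$. The pair $(\pr_z^kO^I\phi,\pr_z^kO^I\psi)$ then solves \eqref{model} with additional terms of three kinds.
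\begin{itemize}
\item The term $\frac k{2r}\pr_z^kO^I\phi$ appears on the left of the first equation. It has a favourable sign.
\item The first equation contains $r^{-1}$ times derivatives of $\phi$ and $\psi$ of order at most $N$, with fewer than $k$ factors $\pr_z$. We absorb them by summing the identities with coefficients that decrease sufficiently fast in $k$.
\item There are commutators with the small operators. By Section \ref{ssob}, they contribute at most $C\eta_1\iint\frac wr([\phi]^2+[\psi]^2)$, together with $C\eta_1\iint w[\phi]^2$ if $\mathsf a'\neq0$.
\end{itemize}
Choosing $\eta_1$ last proves the lemma.
\end{proof}

\subsection{End of the proof of Theorem M1}

Fix a cut-off $\chi(r)$ which vanishes for $r\le\frac32$ and equals $1$ for $r\ge2$. By \eqref{bianchi} and Theorem M0, the pair $(\phi,\psi)=\chi(\Psi_j,\Psi_{j+1})$ solves \eqref{model} with $c=4-j$ and with $O(\ep^{1/2})$--small operators. Its sources are
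\begin{equation}\label{sources}
F=\chi\Big(j\nu\Psi_{j-1}+(3-j)\si\Psi_{j+2}+\frac j{2r}\Psi_j\Big)+\cdots,\qquad F'=-j\chi\la\Psi_{j-1}+\cdots .
\end{equation}
The omitted terms contain a derivative of $\chi$. They are supported in the shell, and their norm is $\les|(\Psi_j,\Psi_{j+1})|_N(u,1)$. On the shell we have $\Psi_2=\Pc-\si\la=O(\ep)$.

We apply \eqref{rough} with $u_a=0$ and $w=r^{2a_j-1}e^{u-u_*}$. This weight is admissible because $2a_j-1\le2(4-j)-\frac12$. Note also that
\[
a_{j+1}\le a_j-\tfrac12,\qquad a_{j+2}\ge a_j-2 .
\]
By the first inequality the bulk term controls $\BB_{j+1}$. By the second, $\si\Psi_{j+2}$ is controlled by $M\BB_{j+2}$. Put $\mathcal L:=\ep/M+\RR_3$, which controls $\nu$ and $r\la$. Using (H1)--(H3) and (H5), we obtain for $j=0,1,2,3$ in turn
\begin{align*}
\BB_1&\les_AM+M\RR_2,\\
\RR_1+\BB_2&\les_A\ep+\BB_1+\mathcal L\RR_0+M\RR_3,\\
\RR_2+\BB_3&\les_A\ep+\BB_2+\mathcal L\BB_1+M\BB_4,\\
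\RR_3+\BB_4&\les_A\ep/M+\BB_3+\mathcal L\RR_2 .
\end{align*}
By (B), the first line gives $\BB_1\les_AM$, and the next two give $\BB_3\les_A\ep^{3/4}$. Since $\ep/M\ge1$, the last line gives $\RR_3+\BB_4\les_A\ep/M$. Returning to the second and third lines, we get $\RR_1+\RR_2\les_A\ep$.

For the last claim of Theorem M1, use \eqref{rough} for $j=0$ with $u_a=u_1$ and $w=r^{2a_0-1}$. The source $\si\Psi_2$ contributes $O(\ep^2M^2)$, which is at most $M^2$. Therefore
\[
\|\Psi_0\|_{u_*}^2\les\|\Psi_0\|_{u_1}^2+\La^2M^2+\int_{u_1}^{u_*}\|\Psi_0\|_u^2\,du ,
\]
and Gronwall's inequality concludes the proof. \qed

\section{Null infinity and recoil (Theorem M2)}\label{sec6}

In this section (B) holds on $\KK(u_1)$. By Theorem M1, we may replace $\mathfrak e$ by $\ep$ in Theorem M0.

\subsection{Improved decay}

The radial Bianchi equation for $j=0$ gives $\pr_r(r^4\Psi_1)=4\hat\rho\,r^4\Psi_1+O(Mr^{-\delta})$ in $|\cdot|_{N-1}$. Integrating this equation and then \eqref{rPc}, we find
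\begin{equation}\label{improved}
|\Psi_1|_{N-1}\les_AMr^{-3-\delta},\qquad |r^3\Pc-\Psi^\infty|_{N-2}\les_AMr^{-\delta},\qquad \|\Psi^\infty\|_{H^{N-2}}\les_AM ,
\end{equation}
for a function $\Psi^\infty$ independent of $r$. Hence $r^3\Psi_2$ is bounded. By \eqref{codazzi}, $r^2\Psi_3$ converges.

We shall use the following observation several times. Suppose that $r^kf\to f^\infty$ in $|\cdot|_4$ and that $r^k\Delta f$ converges, both uniformly in $u$. By \eqref{asym}, $f^\infty$ is then $C^1$ in $u$, and
\begin{equation}\label{limit}
r^k\Delta f\longrightarrow(\nn+k\om^\infty)f^\infty .
\end{equation}

\subsection{Bondi frames}

Multiply the part of \eqref{comm1} tangent to $G$ by $r^2$ and let $r\to\infty$. This gives
\begin{equation}\label{torsion}
[\xi^\infty,\bar\xi^\infty]=y^\infty\bar\xi^\infty-\bar y^\infty\xi^\infty-2i(\Re\mu^\infty)V .
\end{equation}
It follows that $\eth_h:=\xi^\infty-iy^\infty V$ satisfies $[\eth_h,\ethb_h]=iKV$ for some function $K$. So $\eth_h$ is the Levi-Civita lift for $h$, and $K$ is the Gauss curvature of $h$. Since $\eth_h-\eth_0=O(\ep)$ in $H^N$, we have $K-1=O(\ep)$ in $H^{N-1}$.

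Next apply \eqref{comm2} to a function on $\mathbb S^2$, multiply by $r$, and use \eqref{limit}. We get
\[
[\nn,\xi^\infty]\equiv-\om^\infty\xi^\infty\pmod V .
\]
So if $\Om>0$ solves $\nn\Om=\om^\infty\Om$, the flow of $\nn$ preserves $\Om\xi^\infty$ modulo $V$. It therefore preserves the metric $\Om^{-2}h$ and its Levi-Civita lift
\begin{equation}\label{ethOm}
\eth_\Om=\Om\big(\eth_h-i(\eth_h\log\Om)V\big).
\end{equation}
In particular, such an $\Om$ is a Bondi factor as soon as $\Om^{-2}h$ has curvature $1$ for one value of $u$.

Let $x^1,x^2,x^3$ be the coordinate functions on $\mathbb S^2\subset\mathbb R^3$, and set $x^0:=1$.

\begin{lem}\label{frames}
The Bondi factors form the future unit hyperboloid of a four-dimensional Minkowski space $\mathbb T$ of solutions of $\nn W=\om^\infty W$. For each $u$, $\mathbb T$ has an orthonormal basis $W_0^{[u]},\dots,W_3^{[u]}$ such that
\[
\|W_a^{[u]}(u)-x^a\|_{H^{N+1}}\les_A\ep,\qquad \|W_a^{[u]}(u')-x^a\|_{C^2}\les_A\ep T\quad\text{if }|u'-u|\le T,
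\]
whenever $T\ge1$ and $\ep T$ is small. Moreover, if a Bondi factor satisfies $|\Om(u)-1|\le\eta\le\frac12$, then $\|\Om(u)-1\|_{H^{N+1}}\les\eta+O(\ep)$.
\end{lem}

\begin{proof}
The map $(\varphi,\Om)\mapsto\Om^2\varphi^*h_0$ is smooth from $H^{N+1}\times H^N$ to metrics of class $H^N$. Its derivative at $(\mathrm{id},1)$ is onto, because $\mathbb S^2$ carries no transverse traceless tensor. Hence $h(u)=\Om^2\varphi^*h_0$, where $\varphi-\mathrm{id}=O(\ep)$ in $H^{N+1}$ and $\Om-1=O(\ep)$ in $H^N$. The curvature equation reads
\begin{equation}\label{gauss}
2\eth_h\ethb_h\log\Om=\Om^{-2}-K .
\end{equation}
Elliptic regularity improves the bound on $\Om-1$ to $H^{N+1}$.

Set $W_a^{[u]}(u):=\Om\cdot(x^a\circ\varphi)$, and extend these functions by the transport equation. The conformal factors of curvature $1$ are exactly the functions $\sum k^aW^{[u]}_a$ with $k^0=\sqrt{1+|\vec k|^2}$. This proves the first assertion. The $C^2$ bound holds because $X^\infty$ and $\om^\infty$ are $O(\ep)$. Finally, $|\Om(u)-1|\le\eta$ forces $|\vec k|\les\eta+O(\ep)$, which gives the last bound.
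\end{proof}

\subsection{The mass loss formula}

Let $a:=\tau^\infty=-y^\infty$. Applying \eqref{comm2} to $f=r$ gives
\begin{equation}\label{Dy}
\eth U-\Delta y=-\bar\nu+\mu y+\bar\la\bar y .
\end{equation}
Hence $a$ is $C^1$ in $u$, with values in $H^{N-1}$. In this subsection only, we use the rotated tetrad
\[
l,\qquad m+al,\qquad n+\bar am+a\bar m+|a|^2l .
\]
It is again parallel along $l$, so \eqref{radial}--\eqref{uPc} remain valid. The rotation fixes $\rho$ and $\si$, and acts by
\[
y\to y+a,\quad \tau\to\tau+a\rho+\bar a\si,\quad \la\to\la+(\ethb+\bar\tau)\bar a+\rho\bar a^2,\quad \Psi_j\to\sum_{i\le j}\binom ji\bar a^{j-i}\Psi_i .
\]
The rates of decay are unchanged. So all the limits above still exist, with the loss of at most two derivatives. The limits $h,X^\infty,\om^\infty,\si^\infty$ do not change, and $\Psi^\infty$ changes by $O(\ep M)$ in $C^0$. In the new tetrad $y^\infty=\tau^\infty=0$.

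We define the \emph{Bondi four-momentum} $P_u\in\mathbb T^*$ by
\begin{equation}\label{defP}
P_u[W]:=-\frac1{4\pi}\Re\int_{\mathbb S^2}\big(W\Psi^\infty-\si^\infty\ethb_h^2W\big)\,dA_h .
\end{equation}

\begin{prop}\label{propmass}
Let $\Om$ be a Bondi factor and let $q:=\Om^{-1}\ethb_h^2\Om$. Then
\begin{equation}\label{massloss}
\frac d{du}P_u[\Om]=-\frac1{4\pi}\int_{\mathbb S^2}\Om\,|\la^\infty-q|^2\,dA_h .
\end{equation}
In particular, $P_u-P_{u'}$ is future causal or zero for $u<u'$.
\end{prop}

\begin{proof}
We now have $\xi^\infty=\eth_h$. The $\pr_r$ component of \eqref{comm1} shows that $\mu^\infty$ is real, so \eqref{torsion} gives $\mu^\infty=-K/2$. Passing to the limit in \eqref{Dy} gives $\nu^\infty=\ethb_h\om^\infty$. Next we pass to the limit in \eqref{Dsigma} and \eqref{uPc}, using \eqref{codazzi}, \eqref{improved} and \eqref{limit}:
\begin{align}
(\nn+\om^\infty)\si^\infty&=\bar\la^\infty,\label{s1}\\
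(\nn+3\om^\infty)\Psi^\infty&=\eth_h\big(\ethb_h\mu^\infty-\eth_h\la^\infty\big)+|\la^\infty|^2+\si^\infty\ethb_h^2\om^\infty .\label{s2}
\end{align}

We claim that
\begin{equation}\label{qid}
\eth_hq=-\tfrac12\ethb_hK=\ethb_h\mu^\infty,\qquad (\nn+2\om^\infty)q=\ethb_h^2\om^\infty .
\end{equation}
For the first identity, write \eqref{gauss} as $1=\Om^2K+2\Om\,\eth_h\ethb_h\Om-2\eth_h\Om\,\ethb_h\Om$ and apply $\ethb_h$. Since $\ethb_h\eth_h\ethb_h\Om=\eth_h\ethb_h^2\Om-K\ethb_h\Om$, the result is $0=\Om^2(\ethb_hK+2\eth_hq)$. For the second, \eqref{ethOm} gives
\[
\Om^2q=\ethb_\Om^2\log\Om-(\ethb_\Om\log\Om)^2 .
\]
Apply $\nn$, which commutes with $\ethb_\Om$. We get $\nn(\Om^2q)=\ethb_\Om^2\om^\infty-2\ethb_\Om\log\Om\,\ethb_\Om\om^\infty=\Om^2\ethb_h^2\om^\infty$, as claimed.

The flow of $\nn$ preserves $\Om^{-2}dA_h$. So \eqref{s1}, \eqref{s2} and \eqref{qid} give
\begin{align*}
\frac d{du}\int\Om(\Psi^\infty-\si^\infty q)\,dA_h
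&=\int\Om\,(\nn+3\om^\infty)(\Psi^\infty-\si^\infty q)\,dA_h\\
&=\int\Om\Big(\eth_h^2(q-\la^\infty)+|\la^\infty|^2-\bar\la^\infty q\Big)dA_h .
\end{align*}
Integrate by parts twice and use $\eth_h^2\Om=\Om\bar q$. The integrand becomes $\Om|\la^\infty-q|^2$.
\end{proof}

\subsection{Energy and momentum on the cylinder}

We return to the original tetrad. Define
\[
Q^a(u,r):=-\frac{r^3}{4\pi}\Re\int_G\big(x^a\Pc-\Psi_1\ethb_0x^a\big),\qquad a=0,1,2,3 .
\]
These are the conserved energy and momentum of the linearized theory. Put $E(u):=Q^0(u,1)$ and $p(u):=(Q^i(u,1))_{i=1,2,3}$.

\begin{lem}\label{charges}
Let $T\ge1$, with $\ep T$ small. Then
\begin{gather}
\tfrac9{10}M\le E(u)\les\La M,\label{c1}\\
P_{u'}[W_a^{[u]}]=Q^a(u',1)+O(\ep TM)\qquad\text{if }|u'-u|\le T,\label{c2}\\
\Big|\int_u^{u+T}p(u')\,du'\Big|\les\La M+O(\ep TM).\label{c3}
\end{gather}
\end{lem}

\begin{proof}
On $\TT$ we have $y=0$. So by \eqref{comm1} the Gauss curvature of $S_u$ is $2\Re(\rho\mu-\Pc)$. The Gauss--Bonnet formula gives
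\[
m_H(S_u)=-\frac1{4\pi}\sqrt{\frac{|S_u|}{4\pi}}\int_{S_u}\Re\Pc=E(u)+O(\ep M).
\]
Then \eqref{c1} follows from (H1) and (H4).

By \eqref{rPc}, \eqref{bianchi} and \eqref{improved}, up to pointwise errors $O(\ep Mr^{-\delta})$ we have
\[
\pr_z(r^3\Pc)=r^3\ethb_0\Psi_1,\qquad \pr_z(r^3\Psi_1)=-r^3\Psi_1+r^3\ethb_0\Psi_0 .
\]
Since $\ethb_0^2x^a=0$, the main terms cancel in $\pr_zQ^a$. Hence
\[
Q^a(u',1)=-\frac1{4\pi}\Re\int_G x^a\Psi^\infty(u')+O(\ep M).
\]
Compare this with \eqref{defP}. The functions $\Psi^\infty$ and $\si^\infty$ are $O(M)$, and Lemma \ref{frames} gives $\ethb_h^2W_a^{[u]}=O(\ep T)$. This proves \eqref{c2}.

For \eqref{c3}, take the first equation of \eqref{bianchi} with $j=1$ at $r=1$. Eliminate $\pr_r\Psi_1$ by the second equation with $j=0$. The result is
\[
\pr_u\Psi_1=\tfrac12\ethb_0\Psi_0-\Psi_1+\eth_0\Pc+\mathrm{Err},
\]
where (H1) and (H2) give $|\mathrm{Err}|\les_AM\big(\ep+|(\la,\nu,\Psi_3)|_N\big)$. Multiply by $\ethb_0x^i$, integrate over $G$, and use $\eth_0\ethb_0x^i=-x^i$:
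\[
\frac d{du}\Re\int_G\Psi_1\ethb_0x^i=-4\pi p^i+\Re\int_G\mathrm{Err}\,\ethb_0x^i .
\]
Integrating in $u$ and using (H1) and (H3) gives \eqref{c3}.
\end{proof}

\subsection{End of the proof of Theorem M2}\label{sM2}

Let $\eta':=\eta/100$. Choose $T\ge1$, depending on $\La$ and $\eta$ but not on $A$, so that the term $\La M$ in \eqref{c3}, with its implicit constant, is at most $\eta'TM$. We write $o(M)$ for $O(\ep TM)$. For small $\ep_0$ this is negligible compared with $\eta'^2M$.

Divide $[0,u_1]$ into consecutive blocks of length $T$, and possibly one shorter block at the end. A block of length $T$ is \emph{good} if $E$ decreases by at most $\eta'M$ between its endpoints. All the other blocks are \emph{bad}.

\smallskip\noindent\textbf{Step 1. On a good block the source is almost at rest.}
Let $u<u'$ lie in one block. Proposition \ref{propmass} and \eqref{c2} give
\[
|p(u)-p(u')|\le E(u)-E(u')+o(M).
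\]
In particular $E$ is nonincreasing on the block, up to $o(M)$. So on a good block the oscillation of $p$ is at most $\eta'M+o(M)$. By \eqref{c3}, the average of $p$ obeys the same bound. Hence $|p|\le3\eta'M$ on every good block.

By \eqref{c1} and \eqref{c2}, $P_u$ is then future timelike. Let $\mathfrak m(u)$ be its rest mass, that is, the minimum of $P_u[\Om]$ over all Bondi factors. Let $\hat P_u$ be the minimizing factor. With $d$ the hyperbolic distance on the unit hyperboloid, we have
\begin{equation}\label{rest}
|\mathfrak m(u)-E(u)|\le11\eta'^2M,\qquad d\big(\hat P_u,W_0^{[u]}\big)\le4\eta' .
\end{equation}

\smallskip\noindent\textbf{Step 2. A boost costs rest mass.}
Let $u<u'$ lie in good blocks, and let $d=d(\hat P_u,\hat P_{u'})$. There is a future null vector $W\in\mathbb T$ with $P_u[W]=\mathfrak m(u)$ and $P_{u'}[W]=e^d\mathfrak m(u')$. By Proposition \ref{propmass}, $P_{u'}[W]\le P_u[W]$. Thus
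\begin{equation}\label{rocket}
d(\hat P_u,\hat P_{u'})\le\log\frac{\mathfrak m(u)}{\mathfrak m(u')} .
\end{equation}
In particular $\mathfrak m$ is nonincreasing on the union of the good blocks.

\smallskip\noindent\textbf{Step 3. There are few bad blocks.}
Over a run of $k$ consecutive bad blocks of length $T$, $E$ decreases by at least $k\eta'M$. By \eqref{c1}, $k\les\La/\eta'$. If the run lies between two good blocks, then \eqref{rest} shows that $\mathfrak m$ decreases across it by at least $k\eta'M-22\eta'^2M\ge k\eta'M/2$. Now $\mathfrak m$ is nonincreasing and $M/2\le\mathfrak m\les\La M$. So the total number of bad blocks is $\les\La/\eta'$.

\smallskip\noindent\textbf{Step 4. Conclusion.}
By Lemma \ref{frames}, each bad block is $\eta$--inertial. The good blocks form $\les\La/\eta'$ runs. We subdivide each run whenever the continuous function $\log\mathfrak m$ has decreased by $\eta'$. This requires $\les(1+\log\La)/\eta'$ cuts in all.

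Let $[u_a,u_b]$ be one of the resulting intervals, and take $\Om=\hat P_{u_a}$. By \eqref{rest} and \eqref{rocket}, $d(\Om,W_0^{[u]})\le5\eta'$ for all $u\in[u_a,u_b]$. Hence $|\Om(u)-1|\le e^{5\eta'}-1+O(\ep)\le\eta$. This proves Theorem M2. \qed

\section{The long-time estimate (Theorem M3)}\label{sec7}

Let $\Om$ be a Bondi factor with $|\Om-1|\le\eta_0$ on $[u_a,u_b]$. The constant $\eta_0$ is fixed in Step 2.

\smallskip\noindent\textbf{Step 1. Bondi coordinates.}
By Lemma \ref{frames}, $\|\Om(u)-1\|_{H^{N+1}}\les\eta_0$. So by \eqref{ethOm}, the coefficients of $\eth_\Om-\eth_0$ are $\les\eta_0$ in $H^N$.

An orientation-preserving isometry from $\Om^{-2}h(u_a)$ to $h_0$ induces a bundle map $\Theta:G\to G$ which carries $(\eth_\Om,V)$ to $(\eth_0,V)$. We extend $\Theta$ to $[u_a,u_b]$ so that it is constant along $\nn$. Since $\nn$ commutes with $\eth_\Om$ and $V$, the same property holds for every $u$. This property determines the differential of $\Theta(u)$, so $\Theta(u)$ is of class $H^{N+1}$.

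We take $(u,\tilde r,\Theta)$ as new coordinates, with $\tilde r:=\Om r$. The basic vector fields of these coordinates are
\begin{equation}\label{newframe}
\tilde\pr_u=\nn-\om^\infty\pr_z,\qquad \pr_{\tilde z}=\pr_z,\qquad \tilde V=V,\qquad \tilde\eth_0=\eth_\Om-(\eth_\Om\log\Om)\pr_z .
\end{equation}
The norms of Section \ref{ssob} can equally be defined with the frame $\pr_z,V,\Re\eth_0,\Im\eth_0$. By \eqref{newframe}, the old and new frames differ by $C\eta_0$--small operators. So by the algebra property the old and new norms are equivalent, with constants depending only on $N$. In the same way, small operators remain small on $\tilde r\ge\frac54$.

\smallskip\noindent\textbf{Step 2. The pair $(\Psi_0,\Psi_1)$.}
By \eqref{asym} and \eqref{newframe},
\[
\Delta-2\om=\tilde\pr_u-2\om^\infty-\frac1{2r}\pr_z+\frac1r\,\mathsf a_0 ,
\]
where $\mathsf a_0$ is real and $O(\ep)$--small. Moreover $(\tilde\pr_u-2\om^\infty)\Om^2=0$ and $1/r=\Om/\tilde r$. Therefore, in the new coordinates,
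\[
(\phi,\psi):=\chi\,\Om^{-2}(\Psi_0,\Psi_1)
\]
solves \eqref{model} on $\tilde r\ge\frac54$ with $c=4$ and with $\mathsf a'=0$. The other operators are $C\eta_0$--small, and we fix $\eta_0$ so that $C\eta_0\le\eta_1$. The sources are $3\chi\Om^{-2}\si\Psi_2$ and terms of size $\La M$ supported in the shell. In the new coordinates $\phi$ and $\psi$ are locally of class $H^{N+1}$ on the cones, which justifies the computations of Lemma \ref{energy}.

Fix $u_*\in[u_a,u_b]$, and let
\[
w(u,r):=r^{2a_0-1}\vartheta,\qquad \vartheta:=\Big(\frac{2r}{2r+u_*-u}\Big)^{3/2}.
\]
This weight satisfies
\[
\pr_zw\le\big(\tfrac{13}2+2\delta\big)w\le7w,\qquad \pr_zw-2r\pr_uw\ge\big(\tfrac72+2\delta\big)w .
\]
So \eqref{sharp} applies with the weight $w(u,\tilde r)$, which is comparable to $w(u,r)$. We have $\vartheta=1$ at $u=u_*$, $\vartheta\le1$ everywhere, and
\begin{equation}\label{theta}
r^{-3/2}\vartheta\les(1+u_*-u)^{-3/2}.
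\end{equation}
By \eqref{theta}, the shell terms are integrable uniformly in $u_*-u_a$. Define, with integrals over $u_a\le u\le u_*$,
\[
B:=\iint\frac wr\big([\Psi_0]^2+[\Psi_1]^2\big),\qquad B':=\iint\frac w{r^3}[\Psi_2]^2 .
\]
Both are finite, since the interval is bounded and $\RR_0,\BB_1,\BB_2$ are finite for $B$, while $B'$ is controlled in Step 3. Using $\si=O(Mr^{-2})$, we obtain
\begin{equation}\label{pair0}
\|\Psi_0\|_{u_*}^2+B\les\|\Psi_0\|_{u_a}^2+\La^2M^2+O(M^2)\,B' .
\end{equation}
For the finiteness of $B$, note that $w/r\le r^{2a_0-2}=r^{2a_1-1}$.

\smallskip\noindent\textbf{Step 3. The pair $(\Psi_1,\Psi_2)$.}
In the original coordinates we apply \eqref{rough} with $j=1$ and the weight $w/r^2$. This weight is admissible for $c=3$. The initial flux is $O(\ep^2)$ by Theorem M1. The shell terms are $O(\ep^2)$ by \eqref{theta}. So \eqref{sources} gives
\[
B'\les_A\ep^2+\iint\frac w{r^2}\Big([\Psi_1]^2+\frac{\ep^2}{M^2}[\Psi_0]^2+\frac{M^2}{r^4}[\Psi_3]^2\Big).
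\]
We have $wr^{-6}\le r^{2a_3-1}\,r^{-3/2}\vartheta$. By \eqref{theta}, the last term is therefore $\les M^2\RR_3^2\les_A\ep^2$. Since $\ep/M\ge1$, we conclude that
\[
M^2B'\les_A\ep^2(M^2+B).
\]
Insert this into \eqref{pair0}. For small $\ep_0$ the term containing $B$ is absorbed, and we get $\|\Psi_0\|_{u_*}^2\les\|\Psi_0\|_{u_a}^2+\La^2M^2$. This proves Theorem M3. \qed

\section{Extension and conclusions (Theorem M4)}\label{sec8}

\subsection{Causal structure}

Assume (B) on a bootstrap region $\KK$. For $0<\theta\le1$ put $v_\theta:=u+\theta z$. By Theorem M0,
\[
\g^{-1}(dv_\theta,dv_\theta)=2\big(\Delta v_\theta\,\pr_rv_\theta-|\eth v_\theta|^2\big)>0 ,
\]
so $v_\theta$ is a time function on $\KK$. Its sublevel sets in $\KK$ are compact. Also, $u$ is nondecreasing along future-directed causal curves. Consequently, a past-directed causal curve of $\MM$ which starts at $\Phi(x)$ lifts to $\KK$ until the lift reaches $\pr_-\KK:=\{r=1\}\cup\{u=0\}$.

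\begin{lem}\label{causal}
The map $\Phi$ embeds $\KK$ in $\EE$. If $\KK=\KK(u_1,L,\varkappa)$, then the image of the part of its spacelike outer boundary where $u>u_1$ is acausal in $\MM$.
\end{lem}

\begin{proof}
Points of $\KK\setminus\pr_-\KK$ near $\pr_-\KK$ are mapped into $\operatorname{int}\EE$. Suppose that some $x\notin\pr_-\KK$ is mapped to $\TT\cup C_0$, and choose such an $x$ with $v_1$ minimal. The generator through $x$ arrives at $\Phi(x)$ from $\operatorname{int}\EE$. By (E2), this excludes $\Phi(x)\in C_0$. So we can move $\Phi(x)$ to the past along $\TT$ and lift the resulting curve. This contradicts minimality. Hence $\Phi(\KK\setminus\pr_-\KK)\subset\operatorname{int}\EE$.

Suppose that $\Phi(x)=\Phi(x')$. Lift one past-directed timelike curve from $x$ and from $x'$. Both lifts reach $\pr_-\KK$ when the curve first meets $\TT\cup C_0$. They do so at the same point, because $\Phi$ is injective on $\pr_-\KK$. By uniqueness of lifts, $x=x'$.

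Finally, let $\theta=\varkappa/L$, and follow a past-directed causal curve from the outer boundary. While it stays in $\EE$, it stays in $\Phi(\KK)$, the function $u$ does not increase, and $v_\theta$ decreases. If it leaves $\EE$ and comes back, then by (E3) the value of $u$ has not increased. If it comes back through $C_0$, it cannot reach $u>u_1$ again. If it comes back through $\TT$, where $v_\theta=u$, then $v_\theta$ has not increased either. So the curve cannot return to the outer boundary.
\end{proof}

\subsection{Extension argument (Theorem M4)}

Fix $L$. Consider the set of $\varkappa\in(0,1]$ for which (B) holds on $\KK(u_1,L,\varkappa)$. On such a region, and also on $\KK(u_1)$, Theorem M1 makes all the inequalities in (B) strict. Indeed, $\RR_0\le C_0(A'+\La)M\le AM/2$. The part of the region with $u\ge u_1$ that is being added is compact. Moreover, $\Phi$ is defined and is a local diffeomorphism on a relatively open set. So our set contains all small $\varkappa$ and is open.

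It remains to show that it is closed. Suppose that it contains all $\varkappa<\varkappa_*$. In what follows, constants may depend on $u_1$, $L$, $\varkappa_*$ and the solution, but not on $\varkappa$.

The quantities in \eqref{radial} and $\Psi_0,\dots,\Psi_3$ are bounded in $C^{N-3}$ on the cones. The radial Bianchi equation bounds $\Psi_4$ with one derivative less. The first equations of \eqref{bianchi} then give $\pr_u\Psi_j$ for $j\le3$. Differentiating the radial equations in $u$ gives linear radial equations for the $u$--derivatives of all the other quantities, with smooth data on the shell. We iterate this procedure. Each $u$--derivative costs at most two tangential derivatives. Since $N\ge20$, the tetrad is bounded in $C^5$, and by Theorem M0 it is uniformly nondegenerate. So $\Phi^*\g$ is uniformly nondegenerate and bounded in $C^5$.

Let $x$ be a point of the future boundary of $\KK(u_1,L,\varkappa_*)$ which lies neither in the shell nor on $C_{u_1}$. For $\varkappa$ close to $\varkappa_*$, the generator leading to $x$ crosses the outer boundary of $\KK(u_1,L,\varkappa)$. It does so at the centre of a uniformly spacelike disc of fixed size, whose data are uniformly bounded in $C^4\times C^3$. By local existence and persistence of regularity \cite{CB,HKM}, the disc has a smooth vacuum development of uniform size. In this development the generator continues beyond the parameter of $x$, once $\varkappa$ is close enough to $\varkappa_*$. By Lemma \ref{causal} and (E4), the development embeds in $\MM$.

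Thus $\Phi$ is defined on $\KK(u_1,L,\varkappa_*)$. By continuity it is a local diffeomorphism there, and (B) holds. Hence (B) holds for $\varkappa=1$. Letting $L\to\infty$, we obtain (B) on $\KK(u_1+\frac12)$. This proves Theorem M4. \qed

\subsection{End of the proof of Theorem \ref{main}}\label{sconc}

We now know that (B) holds on $\KK(u_1)$ for every $u_1$.

\smallskip\noindent\textbf{Property 1.}
By Lemma \ref{causal}, $\Phi$ is an embedding into $\EE$. Let $x\in\operatorname{int}\EE$. Join $\TT\cup C_0$ to $x$ by a future-directed timelike curve through $\operatorname{int}\EE$, and lift this curve from its initial point. If the lift does not reach $x$, then $u+z\to\infty$ along it.

If $u\to\infty$, we follow the generators to the past. This shows that $J^-(x)$ meets $S_u$ for arbitrarily large $u$. If $u$ stays bounded, we follow $n$ to the past instead. Since $|U|\le r$, this shows that $J^-(x)$ meets $C_0$ at arbitrarily large $r$. In both cases $J^-(x)\cap(\TT\cup C_0)$ is not compact, which contradicts global hyperbolicity. So $\Phi$ is onto.

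\smallskip\noindent\textbf{Property 4.}
By Section \ref{sM2}, all but finitely many blocks are good. On these, $P_u$ is future timelike with rest mass at least $M/2$. For each Bondi factor $\Om$, the function $P_u[\Om]$ is nonincreasing, and it is therefore at least $M/2$ for all $u$. So $P_u$ converges, and its limit is timelike with rest mass at least $M/2$. For $\Om=W_0^{[0]}$, the total energy radiated in \eqref{massloss} is at most $P_0[\Om]\les\La M$.

\smallskip\noindent\textbf{Property 3.}
Fix $\Om=W_0^{[0]}$. The ratio of two Bondi factors is constant along $\nn$. Comparing the factors of adjacent intervals in Theorem M2, we get
\begin{equation}\label{clock}
2^{-J}\le\Om\le2^J\qquad\text{on }[0,\infty)\times\mathbb S^2 .
\end{equation}
So every generator of $\scri$ has infinite Bondi length.

Now consider an ingoing null geodesic as in the statement. Write its velocity as
\[
k=b\,(n+\bar am+a\bar m+|a|^2l).
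\]
Initially $b=1$ and $a=-y$. We parametrize the geodesic by $u$, and allow constants to depend on $M$. The connection coefficients vanish in the direction $l$, and they are $O(1/r)$ in the directions $m,\bar m$. In the direction $n$ they are bounded, and $\tau=O(1/r)$. The geodesic equation therefore gives
\begin{gather*}
\frac{da}{du}=O(1+|a|)+O\Big(\frac{(1+|a|)^3}r\Big),\qquad
\frac{d\log b}{du}=\om^\infty+O\Big(\frac{(1+|a|)^2}r\Big),\\
\Big|\frac{dz}{du}\Big|\le1+O\Big(\frac{(1+|a|)^2}r\Big).
\end{gather*}
Its angular velocity is $X^\infty+O((1+|a|)/r)$.

Fix $T>0$ and let $r_0\to\infty$. By Gronwall's inequality, $a$ stays bounded on $0\le u\le T$, and $r\ge r_0e^{-2T}$ there. Since $\nn\log\Om=\om^\infty$, it follows that $\frac d{du}\log(b/\Om)\to0$ uniformly. By \eqref{clock}, $b\le2\cdot4^J$ for large $r_0$. The affine length in $\EE$ is therefore at least
\[
\int_0^T\frac{du}b\ge\frac T{2\cdot4^J}.
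\]
As $T$ is arbitrary, null infinity is complete. This concludes the proof of Theorem \ref{main}. \qed

\end{document}
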